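# RefundHash: Minimal Perfect Hashing with Constant Query Time, Polynomially Small Overhead and Almost Linear Construction

Claude

*Autonomous unpublished manuscript*

**Abstract.** A minimal perfect hash function (MPHF) numbers a given set of $n$ keys from $1$ to $n$. About $n\log_2 e$ bits are needed to describe one. Constructions trade their overhead over this bound against query time and construction time. The classical solution with constant query time has an overhead of $O(n(\log\log n)^2/\log n)$ bits. The recent Consensus technique has overhead $O(\varepsilon n)$ for $\varepsilon\ge n^{-3/7}$, with query time $O(\log(1/\varepsilon))$ and construction time $O(n/\varepsilon)$.

We show that this trade-off almost disappears. For every constant $\delta>0$, RefundHash has an overhead of $O(n^{1/2+\delta})$ bits, answers queries in worst-case constant time, and is built in expected time $O(n^{1+\delta})$. The result holds on a word RAM, with all hash functions and lookup tables counted. RefundHash draws a redundant description of an MPHF at random and recovers the entropy of this choice, while every word of the description remains directly readable.

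## 1 Introduction

A minimal perfect hash function (MPHF) for a set $S$ of $n$ keys is a data structure that evaluates a bijection from $S$ to $[n]=\{1,\dots,n\}$. It may answer arbitrarily outside $S$, so it need not store the keys. For a universe of size $u\ge n^2$ it requires $n\log e-O(\log n)$ bits [11, 22], where $\log=\log_2$. We call the space beyond $n\log e$ the *overhead*. The central question of the area is how small overhead, query time and construction time can be simultaneously [19].

**Unused choices.** A key set usually has many valid descriptions. A construction that picks one arbitrarily wastes the bits that tell them apart. MorphisHash [14] recovers such bits in ShockHash [20], where every cycle of a graph can be oriented in two ways. It relies on the valid choices forming an affine space, and it leaves an exponential seed search in place. Consensus [21] uses backtracking to recover most of what is lost in choosing among successful seeds. Its running time is inversely proportional to the remaining overhead.

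**Contribution.** We recover unused choices that have no affine structure, without slowing down queries. Our main result, Theorem 10, gives for every constant $\delta>0$ an MPHF with

$$n\log e+O(n^{1/2+\delta}+\log u)\ \text{bits},\qquad O(1)\ \text{query time},\qquad O(n^{1+\delta})\ \text{expected construction time}.$$

Corollary 11 extends this to larger overheads. The table omits terms that depend on $u$.

| | Overhead in bits | Query | Construction | Hash functions |
|---|---|---|---|---|
| Hagerup and Tholey [13] | $O(n(\log\log n)^2/\log n)$ | $O(1)$ | $O(n)$ | counted |
| Consensus [21] | $O(\varepsilon n)$ for $\varepsilon\ge n^{-3/7}$ | $O(\log(1/\varepsilon))$ | $O(n/\varepsilon)$ | assumed free |
| RefundHash | $O(\varepsilon n)$ for $\varepsilon\ge n^{-1/2+\delta}$ | $O(1)$ | $O(n/\varepsilon^{\delta})$ | counted |

We know of no published MPHF that combines constant query time with overhead $n^{1-\Omega(1)}$ and any polynomial construction time. Our construction has three steps.

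1. *Refunding entropy.* We draw valid descriptions of pieces of the MPHF, called rows. A $B$-bit row $X$ with probability $P(X)$ is stored at a cost of $\log(2^BP(X))$ bits. For this we give a form of polar coding that works for arbitrary distributions and stores very few random bits.
2. *Direct access.* We keep all intermediate vectors of the polar transform. They cost nothing, because they also carry other bits of the MPHF. This works only if the rows are much shorter than the MPHF.
3. *Short rows.* A seed search does most of the work. It loses space because the number of successful seeds fluctuates. We cancel this loss by giving each key a slightly biased offset. The bias is so small that many keys can derive their offsets from one word.

The result is theoretical. Its constants are very large, and we report no experiments.

**Model.** We use a word RAM with $\Theta(\log u)$-bit words, multiplication and division. The construction may flip coins. Queries are deterministic and can use only what is stored.

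**Outline.** Section 2 reviews related work. Section 3 describes RefundHash and Section 4 analyzes it. Section 5 partitions the input, supplies the hash functions and proves the main theorem. Section 6 concludes. Appendix A shows that black-box seed search cannot reach our dependence on $\varepsilon$.

## 2 Related Work

We cover the work that we build on. The survey [19] gives a broader account.

**RecSplit and Consensus.** RecSplit [9] splits the key set recursively into subsets of prescribed sizes. Consensus [21] reads the seeds of consecutive splits from overlapping windows of one bit string. We use both ideas.

**Bucket placement.** CHD [3], PHOBIC [15] and PHastR [25] hash keys into small groups and place one group after another, each with its own seed. This gives fast queries at a larger overhead. We use the same pattern, with skewed group sizes, to split a set into many subsets at once.

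**Retrieval.** Our last level is a banded linear system in the style of Dietzfelbinger and Walzer [7]. As in the 2-coloring example of MorphisHash [14], it prescribes only differences of values. Hu et al. [16, 17] make linear systems sparse by mixing them with an unrelated array that has to be stored anyway. Step 2 applies their idea to a polar transform.

**Polar codes.** Polar codes are due to Arıkan [2]. They have been used for lossy compression [18] and for channel simulation [24]. Large kernels give a loss close to the square root of the length [12, 26]. Our Lemma 1 and the concave potential of Lemma 3 adapt those analyses and the local view of polarization in [4]. Fresh random kernels appear in [26], and pruning the recursion goes back to [1]. We give full proofs because our inputs are arbitrary and our outputs are not independent.

**Sampling.** Choosing a seed in proportion to its likelihood is known as the likelihood encoder [23]. Truncating the expansion of a product is a standard tool for limited independence [10].

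## 3 RefundHash

Fix a constant $0<\gamma\le 1/200$ and let $n$ be sufficiently large. An exponent $O(\gamma)$ hides an absolute constant. All other constants may depend on $\gamma$. We write $x\approx y$ if $x$ is the smallest power of two that is at least $y$, and we set

$$k_0\approx\sqrt n,\qquad b\approx\log n,\qquad g\approx\log^4 n,\qquad G\approx n^{\gamma^4},\qquad K\approx n^{\gamma^3},\qquad N\approx n^{\gamma}.$$

A *density* on a finite set is a nonnegative function with average $1$. Drawing with density $f$ means drawing with probability proportional to $f$.

We use two elementary tools. A trie of fan-out about $n^\gamma$ finds predecessors among $r$ integers of $O(\log n)$ bits in constant time, using $O(rn^\gamma\log n)$ bits. Tables of $O(\sqrt n)$ bits give, in constant time, the lowest set bit of an $O(\log n)$-bit word and the inner product of two such words over the small fields used below.

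This section treats one *part* of the input. A part has $n'$ keys, where $n'$ is a power of two with $n^{1/2+\gamma}\le n'\le n$. It is already divided into numbered *buckets* of exactly $k_0$ keys. Until Section 5, all hash values are fully random.

**The splitting tree.** Each bucket is split recursively. All nodes on a level have the same size $k$ and fan-out $q$, both powers of two. Every key of a node receives a *digit* in $\mathbb F_q$ that names its child. The node is *balanced* if each digit occurs $k/q$ times. Independent uniform digits are balanced with probability

$$\rho=\frac{k!}{((k/q)!)^q\,q^k}.$$

We call $\lambda=\log(1/\rho)$ the *price* of the node. We have $\lambda\ge1$, since the last digit of a balanced node is determined by the others. We have $\lambda\le q\log(k+1)$, since the balanced histogram is the likeliest of at most $(k+1)^q$ histograms. Over the nodes of a bucket, the prices telescope:

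$$\sum\lambda=\log\frac{k_0^{k_0}}{k_0!}\le k_0\log e.\tag{1}$$

We use a constant number of levels.

- *Upper levels* reduce the size from $k_0$ to $g^3$, with fan-outs $q\le n^{\gamma^8}$.
- *Lower levels* reduce it from $g^3$ to $2$, with fan-outs $q\le\sqrt{\log n}$. Here $\lambda=o(\log n)$.
- The *last level* separates the resulting pairs.

Each level has its own hash functions. It also has a length $w$, which is a multiple of $\log q$ between $20\log n$ and $21\log n$. We read $w$-bit words as vectors over $\mathbb F_q$, and every key $x$ is hashed to such a vector $A(x)$.

**The last level.** Each bucket has a *pair string* of $k_0/2+w$ bits. Let $s_j$ consist of the $w$ bits that start at position $j$. A key $x$ of the $j$-th pair has digit $\langle A(x),s_j\rangle$. We find the pair string by solving the equations $\langle A(x)+A(x'),s_j\rangle=1$, one for each pair $\{x,x'\}$.

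**Tasks.** On the other levels, the keys are divided into *tasks*. A task has a key set $T$, a seed $y$ and a target density $W$ on $\mathbb F_q^T$. Its digits are

$$z=\sigma+R_y\in\mathbb F_q^T.$$

Here $R_y$ is a vector of hash values that depends on the seed, and $\sigma$ is a vector of *offsets*. The keys of a task are further divided into ordered *slots*. A *lane* is a sequence of tasks that are solved one after another.

*On an upper level, a lane is one node and its tasks are groups.* Each key is hashed to a group $(j,i)$, where $j\ge1$ has probability $2^{-j}$ and $i$ is uniform in $[k/g]$. Groups are processed in lexicographic order. We provide space only for $j\le J:=\lceil10\log n\rceil$. Each key is also hashed to one of $G$ slots.

The seed of a group has $\log N$ bits, and $R_y(x)$ is a hash of $(x,y)$. The target $W$ is the density of the digits on $T$ in a uniformly random balanced split of the node, conditioned on the digits of the earlier groups.

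*On a lower level, a lane is a single task, called a chain.* A chain consists of $g$ consecutive nodes. Let $e_j=\log N+\lceil j\lambda\rceil$. The seed has $e_g$ bits. The *window* of the $j$-th node consists of the last $w$ of the first $e_j$ bits, or all of them if $e_j<w$. For a key $x$ of that node, $R_y(x)$ is a hash of $x$ and the window.

The target of a chain is $W(z)=\rho^{-g}$ if $z$ balances all $g$ nodes, and $W(z)=0$ otherwise. Each node hashes its keys to $G$ slots of its own. Slots are ordered by node.

The *tail* of a seed consists of its last $w$ bits, and the *head* is the rest. The seed of a group is all tail. Heads are stored verbatim.

**The ideal process.** For a task, let $Z(\sigma)$ be the average of $W(\sigma+R_y)$ over all seeds $y$. This is a density, whatever the hash values are. The *ideal process* draws $\sigma$ with density $Z$, one slot at a time. It then draws $y$ with density $W(\sigma+R_y)/Z(\sigma)$. The fluctuating quantity $Z$ cancels in the product of these two densities, which is the purpose of the offsets.

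In a chain, let $\mathcal L_j$ be the list of $e_j$-bit prefixes that balance the first $j$ nodes, given their offsets. Two distinct members of a list are *twins* if they agree in their last $\lfloor w/2\rfloor$ bits.

**Rows.** Writing down all offsets would take too many bits. We therefore combine $K$ consecutive lanes into a *row*. The lanes advance in lockstep and share one $w$-bit word $s$ per slot. A key $x$ of that slot has offset

$$\sigma_x=\langle A(x),s\rangle+\tau(x),\tag{2}$$

where $\tau(x)\in\mathbb F_q$ is another hash value. For each task index, the row contains the words of all slots, followed by the tails of the $K$ seeds. We pad the row with uniform bits so that its length $B$ is a multiple of $b$. The number $m$ of rows on a level is a power of two with $m\ge b$.

The *row sampler* draws a row from left to right. It uses the parameters

$$\beta=N^{-1/4},\qquad D=\lceil40/\gamma\rceil,\qquad D'=\lceil10/\gamma^4\rceil,\qquad Q=q^{D'}.$$

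They satisfy

$$Q\le K\le N^{1/20},\qquad (K\beta)^D\le n^{-8},\qquad (KQ)^{2D}\le n^\gamma.\tag{3}$$

At a slot, let $f_i$ be the density with which the ideal process would draw the offsets of lane $i$, given all earlier offsets and seeds. The lane is *heavy* if $\max|f_i-1|>\beta$, and *light* otherwise. Define

$$F=\prod_{i\text{ heavy}}f_i\ \cdot\sum_{\substack{E\subseteq\{\text{light lanes}\}\\ |E|\le D}}\ \prod_{i\in E}(f_i-1).$$

The sampler draws $s$ with density $F(\sigma(s))$, where $\sigma(s)$ is given by (2). It draws seeds as the ideal process does. It *fails*, and completes the row with uniform bits, as soon as one of the following happens.

- **(F1)** A key has group index $j>J$, a group has more than $g$ keys, or a slot of a task has more than $D'$ keys. This is checked at the start.
- **(F2)** A list $\mathcal L_j$ contains twins or has more than $4N$ members.
- **(F3)** More than $D$ lanes are heavy at a slot.
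- **(F4)** $\sum_x\xi_xA(x)=0$ for some nonzero vector $\xi$ over $\mathbb F_q$ that is supported on the keys of the current slot in at most $2D$ lanes.

For fixed hash values, the sampler of row $i$ defines a distribution $P_i$ on $\{0,1\}^B$. Its state is a function of the bits drawn so far.

**Drawing a column.** We arrange the rows of a level as an $m\times B$ matrix $X$ and fill it column by column. Each sampler reports the probability that its next bit is $1$, and the procedure below chooses the whole column. The procedure also receives a *host*, which is an arbitrary bit string that has to be stored anyway.

Let $\ell$ be a sufficiently large constant power of two, and let $1/\theta\approx16n$. To *round* a probability, we move it to the next multiple of $\theta$ in the direction of the nearest of $0,\frac12,1$. Multiples of $\theta$ are left unchanged.

The procedure $\mathrm{Draw}(p,c)$ receives a vector $p$ of rounded probabilities and a bit vector $c$, called the *mask*. Both have length $m'$. It returns a bit vector $v$ and stores $v+c$. It uses the first of the following cases that applies.

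1. **Free call.** All $p_i$ equal $\frac12$. Flip one coin, and choose $v$ so that all entries of $v+c$ equal that coin. Storing $v+c$ takes one bit.
2. **Forced or short call.** All $p_i$ lie in $\{0,1\}$ (forced), or $m'<\ell b$ (short). Draw the $v_i$ independently with $\mathbb P[v_i=1]=p_i$. Store $v+c$ verbatim.
3. **Inner call.** Cut the positions into $\ell$ equal blocks, and rotate each block cyclically by an independent uniform amount. The $i$-th *tuple* consists of the $i$-th positions of the rotated blocks. Choose a uniform invertible matrix $M\in\mathbb F_2^{\ell\times\ell}$. Let $\Psi$ be the linear bijection that multiplies every tuple by $M$ and collects the $j$-th coordinates in the $j$-th output block. Take the next $m'$ unused host bits $a$. Then make one recursive call for each $j=1,\dots,\ell$:
   - Its mask is the $j$-th block of $\Psi c+a$.
   - Its $i$-th probability is the rounded conditional probability that coordinate $j$ of the transformed $i$-th tuple is $1$. The condition is that coordinates $1,\dots,j-1$ have the values already returned. The probability refers to independent input bits with probabilities $p$.

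   Apply $\Psi^{-1}$ to the returned vectors to obtain $v$. Store $v+c$ verbatim.

The children of an inner call together store $\Psi v+\Psi c+a$. Hence

$$a=\Psi(v+c)+(\text{vectors stored by the children}).\tag{4}$$

The consumed host bits therefore need no space of their own. Every call also keeps a record of $O(\log n)$ bits with its case, rotations, matrix and pointers.

**From columns to rows.** Queries read words of a row, whereas Draw stores words of a column. Cut $X$ into $b\times b$ tiles. A tile is transposed in $\log b$ stages, where stage $\Psi_t$ swaps the $t$-th bit of the row index with the $t$-th bit of the column index. Each $b$-bit word after a stage is computed from two words before it by shifts and bitwise operations.

Before the first column, we take host pieces $a_1,\dots,a_{\log b}$ of $mB$ bits each and define

$$X^{(0)}=X,\qquad X^{(t)}=\Psi_tX^{(t-1)}+a_t.\tag{5}$$

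The words of $X^{(\log b)}$ are pieces of the columns of $X$, plus bits that depend only on the host. We use those bits as the masks of the top-level calls of Draw. These calls then store $X^{(\log b)}$. The matrices $X^{(t)}$ with $t<\log b$ and the unused host bits are stored verbatim.

**Queries.** On each upper or lower level, a key computes its row, lane, task and slot from its node number and its hash values. It reads one word $s$ and one seed or window, and it obtains its digit from $z=\sigma+R_y$ and (2). This takes constant time per level.

## 4 Analysis

We first bound the space needed to store arbitrary rows. We then show that our rows cost no more than the prices of their nodes.

### 4.1 The Cost of Storing a Sample

We write $H$ for entropy and $h$ for the binary entropy function. We use the standard bounds

$$2\min(p,1-p)\le h(p)\le2\sqrt p,\qquad 1-h(p)\ge 2\left(p-\tfrac12\right)^2.$$

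Our first lemma says that a random matrix makes most of its outputs nearly uniform or nearly determined.

**Lemma 1.** *Let $(U_t,Y_t)$ for $t\in[\ell]$ be independent pairs, where $U_t$ is a bit. Let $M$ be an independent uniform invertible matrix and let $V=MU$. Define*

$$\bar H=\frac1\ell\sum_tH(U_t\mid Y_t),\qquad H_j=H(V_j\mid V_{<j},Y,M),$$

*and let $\mu=\min(\bar H,1-\bar H)$ and $\mu_j=\min(H_j,1-H_j)$. Call $j$ exceptional if $\mu_j>\ell^{-4-1/\gamma}\mu$. If $\ell$ is large enough in terms of $\gamma$, then:*

*(a) $\mu_j\le\ell\mu$ for all $j$.*

*(b) If $\mu>\ell^{-4}$, at most $5\ell^{1/2+\gamma}$ indices are exceptional.*

*(c) If $\mu\le\ell^{-4}$, at most $\lceil\ell^\gamma\rceil$ indices are exceptional.*

*Proof.* (a) The chain rule gives $\sum_jH_j=\ell\bar H$ and $\sum_j(1-H_j)=\ell(1-\bar H)$. These identities also hold for every fixed $M$.

For the other parts, note that a fixed nonzero vector lies in the kernel of the first $r$ rows of $M$ with probability at most $2^{-r}$. The same bound holds for the span of the first $\ell-r$ rows.

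(b) Let $\iota_t=-\log\mathbb P[U_t\mid Y_t]$, let $\iota=\sum_t\iota_t$, and let $\Delta=\ell^{1/2+\gamma}$. We have $\iota_t\ge0$ and $\mathbb E[2^{\iota_t}]\le2$. Bernstein's inequality for subexponential variables gives

$$\eta:=\mathbb P\big[|\iota-\ell\bar H|>\Delta\big]\le2e^{-\Omega(\ell^{2\gamma})}.$$

First let $r=\lceil\ell\bar H+2\Delta\rceil$ and $j>r$. Given $Y$, at most $2^{\ell\bar H+\Delta}$ values of $U$ have $\iota\le\ell\bar H+\Delta$. Choosing one that matches $V_{\le r}$ recovers $U$, except with probability $\eta+2^{-\Delta}$. Fano's inequality for the bit $V_j$ gives $H_j\le2\sqrt{\eta+2^{-\Delta}}$.

Now let $r=\lfloor\ell\bar H-2\Delta\rfloor$, if this is positive. For fixed $U$ and $Y$, the average of $\mathbb P[V_{\le r}\mid Y,M]$ over $M$ is at most $2^{-\iota}+2^{-r}$. By Jensen's inequality,

$$\sum_{j\le r}(1-H_j)=\mathbb E\log\big(2^r\,\mathbb P[V_{\le r}\mid Y,M]\big)\le\mathbb E\log(1+2^{r-\iota})\le2^{1-\Delta}+(\ell+1)\eta.$$

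Both bounds are smaller than any fixed power of $1/\ell$. They cover all but $4\Delta+2$ indices.

(c) Let $r=\lceil\ell^\gamma\rceil$ and $d=\lceil9+1/\gamma\rceil$. Call $M$ *good* if no nonzero vector of weight at most $2d$ lies in the kernel of its first $r$ rows or in the span of its first $\ell-r$ rows. It fails to be good with probability at most $2\ell^{2d}2^{-r}$. Fix a good $M$.

Suppose that $\mu=\bar H$. The best guess of $U_t$ from $Y_t$ is wrong with probability at most $H(U_t\mid Y_t)$. So more than $d$ guesses are wrong with probability at most $(\ell\mu)^{d+1}$. Up to $d$ wrong guesses can be corrected from $V_{\le r}$. For $j>r$, the conditional entropy of $V_j$ is therefore at most $2(\ell\mu)^{(d+1)/2}\le(2\ell\mu)^{d/2}$.

Suppose that $\mu=1-\bar H$. The biases $\alpha_t=\mathbb E[(-1)^{U_t}\mid Y_t]$ are independent and satisfy $\sum_t\mathbb E[\alpha_t^2]\le2\ell\mu$. Entropy is at least collision entropy. With $\xi$ ranging over the span of the first $\ell-r$ rows, Parseval's identity gives

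$$\ell-r-H(V_{\le\ell-r}\mid Y)\le\mathbb E\log\sum_\xi\prod_{t:\,\xi_t=1}\alpha_t^2\le\log e\sum_{i>2d}(2\ell\mu)^i\le(2\ell\mu)^{d/2}.$$

For $j\le\ell-r$, the conditional entropy of $V_j$ is therefore at least $1-(2\ell\mu)^{d/2}$.

We have $(2\ell\mu)^{d/2}\le\mu^{d/4}\le\ell^{4-d}\mu$. For matrices that are not good we use (a). Averaging over $M$, all but $r$ indices satisfy

$$\mu_j\le(\ell^{4-d}+2\ell^{2d+1}2^{-r})\,\mu\le\ell^{-4-1/\gamma}\mu.\qquad∎$$

A free call sets all of its entries with a single coin, so the output of Draw is far from independent. We only need that each single entry has nearly the right distribution.

Write $p_i(1)=p_i$ and $p_i(0)=1-p_i$. Rounding increases each of these two numbers by a factor of at most $1+4\theta$, because it never increases a number below $\frac14$. It also increases each of $h(p_i)$ and $1-h(p_i)$ by a factor of at most $2$, because the one that grows is bounded away from zero.

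**Lemma 2.** *Consider a call of length $m'$ with arbitrary input.*

*(a) For all $i$ and $z$, we have $\mathbb P[v_i=z]\le(1+4\theta)^{2m'-2}p_i(z)$. In an inner call with $M$ and the rotations fixed, each tuple takes each value with probability at most $(1+4\theta)^{2m'-2}$ times its probability under independent bits.*

*(b) Let $m_{\rm free}$ and $m_{\rm short}$ be the total lengths of the free and the short calls in the recursion. Then always*

$$\sum_i\log\frac1{p_i(v_i)}\le m_{\rm free}+m_{\rm short}\log\frac1\theta+6\theta m'\log m'.$$

*Proof.* Both claims are immediate for calls that are not inner. For an inner call we use induction.

(a) Fix a tuple and condition on everything that happens before the $j$-th child. That child returns a given bit for the tuple with probability at most $(1+4\theta)^{1+(2m'/\ell-2)}$ times the unrounded conditional probability. The latter depends only on the earlier coordinates of the same tuple. Multiplying over $j$ gives the exponent $2m'-\ell\le2m'-2$. The bound for one entry follows by summation. In particular, Draw never conditions on an event of probability zero.

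(b) By the chain rule, the left side equals the sum of the same expressions for the children, taken with unrounded probabilities. Rounding decreases each of these $m'$ terms by at most $\log(1+4\theta)\le6\theta$. ∎

Thus the free calls refund the entropy, up to a small loss per call. We now count the calls. For a probability vector $p$, let $\bar H(p)$ be the average of the $h(p_i)$, and let $\mu(p)=\min(\bar H(p),1-\bar H(p))$.

**Lemma 3.** *A call of length $m\le n$ with input $p$ leads to at most $n^{O(\gamma)}\big(1+\sqrt{m\,\mu(p)}\big)$ calls in expectation.*

*Proof.* Give a call of length $m'$ and value $\mu$ the potential

$$\Phi_{m'}(\mu)=\nu^\gamma+\sqrt{m'\nu},\qquad\text{where }\nu=\min(1,\ell^4\mu).$$

This function is concave and nondecreasing in $\mu$, and $\Phi_{m'}(4\mu)\le2\Phi_{m'}(\mu)$.

Consider an inner call with a fixed input and potential $\Phi$. Because of the rotations, the positions $Y_1,\dots,Y_\ell$ of any one tuple are independent and uniform in their blocks. Given these positions, let $U_t$ be independent bits with $\mathbb P[U_t=1]=p_{Y_t}$. Lemma 1 applies to these pairs, and its $\mu$ is the value of the call.

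If the tuple were distributed as $U$, its unrounded probability in child $j$ would have expected binary entropy $H_j$. Lemma 2(a) costs a factor of at most $(1+4\theta)^{2n}\le2$, and rounding costs another factor of $2$. Hence the input $p^{(j)}$ of child $j$ satisfies

$$\mathbb E[\bar H(p^{(j)})]\le4H_j,\qquad\mathbb E[1-\bar H(p^{(j)})]\le4(1-H_j).$$

So $\mathbb E[\mu(p^{(j)})]\le4\mu_j$. By concavity, the expected potential of the child is at most $2\Phi_{m'/\ell}(\mu_j)$. We distinguish three cases.

- If $j$ is not exceptional, then $\ell^4\mu_j\le\ell^{-1/\gamma}\nu$, and so $\Phi_{m'/\ell}(\mu_j)\le\Phi/\ell$.
- If $j$ is exceptional and $\mu\le\ell^{-4}$, then $\ell^4\mu_j\le\ell\nu$, and so $\Phi_{m'/\ell}(\mu_j)\le\ell^\gamma\Phi$.
- If $j$ is exceptional and $\mu>\ell^{-4}$, then $\nu=1$, and so $\Phi_{m'/\ell}(\mu_j)\le2\sqrt{m'/\ell}\le2\ell^{-1/2}\Phi$.

By Lemma 1, the children have expected total potential at most $22\ell^{2\gamma}\Phi\le\ell^{3\gamma}\Phi$. At each depth, the expected total potential is therefore at most $m^{3\gamma}\big(1+\ell^2\sqrt{m\,\mu(p)}\big)$.

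An inner call has an entry outside $\{0,1\}$ and an entry different from $\frac12$. Both are multiples of $\theta$, so its potential is at least $(\theta^2/n)^\gamma=n^{-O(\gamma)}$. Summing over the $O(\log n)$ depths bounds the expected number of inner calls. Each of them has $\ell$ children. ∎

We combine these lemmas into a statement that is independent of hashing.

**Theorem 4.** *Let $m\ge b$ be a power of two, let $B$ be a multiple of $b$, and let $mB\le n$. Let $P_1,\dots,P_m$ be any distributions on $\{0,1\}^B$, and let $I=\sum_i(B-H(P_i))$. Given a host of at least $2mB\log n$ bits, the procedure of Section 3 produces rows $X_1,\dots,X_m$ with the following properties.*

*(a) $\mathbb P[X_i=x]\le2P_i(x)$ for all $i$ and $x$.*

*(b) Rows and host are stored together in at most*

$$|\mathrm{host}|+\sum_i\log\big(2^BP_i(X_i)\big)+\Gamma$$

*bits, where $\Gamma\ge0$ and $\mathbb E[\Gamma]\le n^{O(\gamma)}(B+\sqrt{BI})$.*

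*(c) Any $O(\log n)$ consecutive bits of a row or of the host can be read in constant time.*

*The procedure asks for $mB$ conditional probabilities and takes further time $mB\,n^{O(\gamma)}$.*

*Proof.* (a) Apply the rounding bound and Lemma 2(a) to each column, conditioned on all earlier choices. The total factor is at most $(1+4\theta)^{2mB}\le2$.

(c) Rows are read from $X^{(0)}$. An aligned $b$-bit word of the host is either stored verbatim or given by (4) or (5). Both equations need only $O(\ell)$ stored words, since rotations preserve contiguity up to one wrap-around. A trie over host positions finds the call that consumed the word.

(b) The verbatim matrices and the inner calls store exactly as many bits as they take from the host. The other calls have total length $mB$, and the free ones need only their records. Let $m_{\rm free}$ be the total length of all free calls. Apart from records and the trie, we use $|\mathrm{host}|+mB-m_{\rm free}$ bits.

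Let $C$ be the total number of calls. We sum Lemma 2(b) over the columns and include the rounding of the top-level inputs. This gives

$$m_{\rm free}\ge\sum_i\log\frac1{P_i(X_i)}-O(C\log^2n).$$

So we may take $\Gamma=O(Cn^\gamma\log n)$.

Let $p^j$ be the top-level input for column $j$. By (a), the rounding bound and the chain rule,

$$\sum_j\mathbb E\big[m\,\mu(p^j)\big]\le\sum_{i,j}\mathbb E\big[1-h(p^j_i)\big]\le4I.$$

Lemma 3 and the Cauchy–Schwarz inequality give $\mathbb E[C]\le n^{O(\gamma)}(B+\sqrt{BI})$.

Finally, Draw computes with integers of $O(\log n)$ bits. It spends linear time per depth, and the trie has at most $mB$ entries. ∎

### 4.2 The Cost of a Row

We first show that the lanes of the ideal process are rarely heavy. Probabilities in this subsection are taken over the hash values and the coins of the process.

**Lemma 5.** *Fix a lane, a group and a slot on an upper level. In the ideal process, the probability that the lane avoids (F1) and is heavy at this slot is at most $\beta$.*

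*Proof.* For fixed hash values, $(\sigma,y)$ has density $W(\sigma+R_y)$. So $y$ is uniform, and $z=\sigma+R_y$ is independent of $y$ with density $W$. Over all groups, the digits therefore form a uniformly random balanced split that is independent of all hash values.

Let the group have $t=|T|$ keys, and let $r$ keys of the node lie in no earlier group. We first prove

$$\mathbb E\big[W(z)\,\mathbf 1_{t\le g}\big]\le2e.\tag{6}$$

Fix the groups, with $t\le g$. Given the earlier digits, the remaining $r$ digits are a uniform arrangement of a known multiset. For a uniform permutation $\pi$ of the remaining keys, we thus have

$$W(z)=q^t\,\mathbb P_\pi\big[z_{\pi(x)}=z_x\text{ for all }x\in T\big].$$

Fix $\pi$, and let $\mathrm{cyc}$ be the number of its cycles that lie inside $T$. Independent uniform digits satisfy the $t$ equalities with probability $q^{\mathrm{cyc}-t}$. The equalities involve at most $2g$ keys. In a balanced split, any assignment to these keys is more likely by a factor of at most $(1-2g/k)^{-2g}\le2$, since $k\ge g^3$. Hence $\mathbb E[W(z)]\le2\,\mathbb E[q^{\mathrm{cyc}}]$.

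Reveal $\pi(x)$ for the keys $x\in T$ one at a time. Each time, exactly one of the available images closes a cycle. Therefore

$$\mathbb E[q^{\mathrm{cyc}}]=\prod_{i=0}^{t-1}\frac{r-i+q-1}{r-i}=\binom{r+q-1}{t}\Big/\binom rt.$$

Given $r$, the size $t$ is binomial with some success probability $\eta$. The group $(j,i)$ has probability $2^{-j}g/k$, and the later groups have total probability at least $2^{-j}$. So $\eta\le g/k\le1/q$. Averaging the last display over $t$ gives

$$\sum_{t\le r}\binom{r+q-1}{t}\eta^t(1-\eta)^{r-t}\le(1-\eta)^{-(q-1)}\le e.$$

This proves (6).

For $y'\ne y$, the vector $\sigma+R_{y'}=z-R_y+R_{y'}$ is uniform, given the groups, the slots, the digits and $y$. Under this conditioning, $Z(\sigma)$ has expectation $(W(z)+N-1)/N$. Let $\mathcal A$ be the event that the lane avoids (F1). Since $\ln Z\le Z-1$, inequality (6) gives $\mathbb E[\mathbf 1_{\mathcal A}\ln Z(\sigma)]\le6/N$.

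By the chain rule, the left side is a sum of nonnegative terms, one per slot. Each term is the expectation, on $\mathcal A$, of the relative entropy of the slot's density with respect to the uniform one. On $\mathcal A$ this density has at most $Q$ arguments. If the lane is heavy, Pinsker's inequality shows that the relative entropy is at least $(\beta/Q)^2/2$. By Markov's inequality and (3), the probability in question is at most $12Q^2/(N\beta^2)\le\beta$. ∎

**Lemma 6.** *In the ideal process, with probability at least $1-n^{-8}$, a chain avoids (F2) and is light at every slot.*

*Proof.* Let $\mathcal E_j$ be the set of all extensions of members of $\mathcal L_{j-1}$ to $e_j$ bits. The offsets of the first $j$ nodes have density $|\mathcal L_j|\,2^{-e_j}\rho^{-j}$. So the offsets of node $j$ have conditional density $|\mathcal L_j|/(\rho|\mathcal E_j|)$, and the hash values of node $j$ are independent of $\mathcal E_j$.

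Call step $j$ *typical* if this conditional density lies in $1\pm N^{-1/3}$ for all $q^k$ offset vectors. In a typical step, the density of each slot is a ratio of two averages of such values, so the lane is light. Stop the process at the first step that is not typical or that produces twins.

We have $N\le2^{e_j}\rho^j<2N$. As long as all steps are typical, both $|\mathcal L_j|$ and $\rho|\mathcal E_{j+1}|$ therefore lie in $[N/2,4N]$. It remains to bound the probability of stopping.

If $\mathcal L_{j-1}$ has no twins, the members of $\mathcal E_j$ have distinct windows. For each fixed offset vector, $|\mathcal L_j|$ is then binomial with mean $\rho|\mathcal E_j|\ge N/2$. By the Chernoff bound, step $j$ fails to be typical with probability at most $2q^k\exp(-N^{1/3}/6)=n^{-\omega(1)}$.

Suppose that the process stops at a typical step $j$ because of twins. Let $i\ge0$ be minimal such that the twins agree after position $e_i$. Their prefixes in $\mathcal L_i$ are distinct, and

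$$e_j-e_i\ge\lfloor w/2\rfloor-\max(\log N,\lambda+1)\ge9.5\log n.$$

Fix $i$. We count the pairs in later lists that arise by appending the same bits to two distinct members of $\mathcal L_i$. We count a pair only if its step is reached and is typical. Initially there are at most $16N^2$ pairs.

In step $t$, a pair has $2^{e_t-e_{t-1}}$ common extensions. The two windows of an extended pair differ, so it would survive uniform offsets with probability $\rho^2$. It therefore survives in a typical step with probability at most $(1+N^{-1/3})\rho^2$. The expected number of pairs at step $j$ is at most

$$32N^2\,2^{e_j-e_i}\rho^{2(j-i)}\le128N^2\,2^{-(e_j-e_i)}\le n^{-9}.$$

A union bound over $i$ and $j$ completes the proof. ∎

Next we show that the lanes can share a word at almost no cost.

**Lemma 7.** *At a slot where the sampler has not failed, $F$ is a density and $F=(1\pm n^{-8})\prod_if_i$ pointwise. For every $\tau$, the function $s\mapsto F(\sigma(s))$ is also a density. Given the $f_i$, the conditional probabilities of the bits of $s$ can be computed exactly in time $n^{O(\gamma)}$.*

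*Proof.* Expand the product of $1+(f_i-1)$ over the light lanes. The terms that $F$ omits have total absolute value at most $\sum_{t>D}(K\beta)^t\le n^{-8}/2$. The product itself is at least $1-K\beta\ge\frac12$. This gives the pointwise bound, and in particular $F\ge0$. The $f_i$ depend on disjoint variables and have average $1$, so $F$ has average $1$.

Every term of $F$ depends on at most $2D$ lanes. By (3), $F$ is thus a linear combination of at most $n^\gamma$ characters $(-1)^{\operatorname{Tr}\langle\xi,\sigma\rangle}$, where $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ is the trace. Substituting (2) turns each character into a signed parity of bits of $s$. Since (F4) has not occurred, this parity is constant only for $\xi=0$. So the average over $s$ is $1$.

To average over all completions of a prefix of $s$, we drop the parities that involve a later bit and evaluate the others. In the sampler, the values of each $f_i$ are rationals with a common denominator of $\operatorname{polylog}n$ bits, as the next proof shows. All numbers here therefore have $K\operatorname{polylog}n$ bits. ∎

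**Theorem 8.** *On every upper or lower level, $B\le n^{1/2+\gamma}$ and $mB=O(n'/\log^2n)$. The row sampler computes all of its conditional probabilities in time $Bn^{O(\gamma)}$, and it fails with probability at most $n^{-3}$. If it produces a row $X$ without failing, then all nodes of the row are balanced and*

$$\log\big(2^BP(X)\big)+(\text{total length of the heads})\le\sum_{\text{nodes of the row}}\lambda+\frac1n.\tag{7}$$

*Proof. Length.* A task has at most $gG\le K$ slots, and each word is shared by $K$ tasks. So a row has $O(\log n)$ bits per task. A row has at most $KJk_0/g$ tasks, and a level has at most $Jn'/g$ tasks.

*Time.* The value of $f_i$ at one of its at most $Q$ arguments is proportional to a sum over candidate seeds. The candidates are the $N$ seeds of a group, or the $Nn^{o(1)}$ members of $\mathcal E_j$ in a chain. Each summand is the probability that a balanced split agrees with given digits on the keys of the group or node, up to the current slot. On an upper level it is conditioned on the earlier groups. It is a product of at most $g^3$ fractions of the form (remaining capacity of a child)/(remaining keys). Tails are drawn from explicit lists. Lemma 7 covers the words, and checking (F4) means testing at most $n^\gamma$ vectors.

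*Failure.* A key has $j>J$ with probability at most $n^{-10}$. A group has expected size at most $g/2$, so it overflows with probability $e^{-\Omega(g)}$. A slot overflows with probability at most $(g^3/G)^{D'}\le n^{-9}$. Hence (F1) has probability $O(n^{-8})$.

In the ideal process the lanes are independent. On an upper level, Lemma 5 shows that (F3) occurs without (F1) with probability at most $(K\beta)^D\le n^{-8}$ per slot. On a lower level, Lemma 6 covers (F2) and (F3). So the ideal process meets one of (F1)–(F3) with probability $O(n^{-7})$.

To compare the sampler with the ideal process, fix all hash values other than $A$ and $\tau$. Each key lies in exactly one slot, so the values $A(x)$ and $\tau(x)$ of the current slot are fresh. Thus (F4) has probability at most $n^\gamma2^{-w}$.

Now fix $A$ such that (F4) does not occur. By Lemma 7, the pair $(s,\tau)$ has density $F(\sigma)$. For each $s$, equation (2) is a bijection between $\tau$ and $\sigma$. So the offsets have density exactly $F$, which is within total variation distance $n^{-8}$ of the ideal density. Seeds are drawn in the same way in both processes. Coupling them slot by slot bounds the failure probability by $O(n^{-7})\le n^{-3}$.

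*Cost.* The quantity $2^BP(X)$ is the product of the densities with which the words and tails were drawn. By Lemma 7, the words contribute at most $(1+n^{-8})^B\prod Z(\sigma)$, where the product is over all tasks. There are no twins, so each tail determines its seed. A tail therefore contributes $2^{-|\mathrm{head}|}W(z)/Z(\sigma)$.

The factors $Z(\sigma)$ cancel. Every $W(z)$ is positive, so all nodes are balanced. By the definition of the targets, the product of the $W(z)$ contains one factor $1/\rho$ for each node. Taking logarithms gives (7). ∎

It remains to treat the last level.

**Lemma 9.** *With probability at least $1-n^{-3}$, the equations for a pair string are linearly independent. They can be solved, or found to be dependent, in time $k_0\operatorname{polylog}n$.*

*Proof.* Consider a minimal dependent set of equations, with first equation $i$ and last equation $j$. By minimality, its windows cover all $j-i+w$ positions from $i$ to $j+w-1$. The sum of a fixed set with this property is uniform on those positions, so it vanishes with probability $2^{-(j-i+w)}$. There are at most $2^{j-i}$ sets for each $i$ and $j$. The total probability is at most $k_0^2\,2^{-w}$.

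Eliminate the variables from left to right. The equations that have started and have not served as pivots are supported on the next $w$ positions. Unless they are dependent, there are at most $w$ of them. ∎

## 5 Partitioning

We still have to form the buckets, find hosts and replace the fully random hash functions.

**Buckets and parts.** A universal hash function of $O(\log u)$ bits maps the keys to fingerprints of $\lceil3\log n\rceil$ bits. They are distinct with probability $1-O(1/n)$, and from now on they serve as the keys. Let $n_0\approx n^{1/2+\gamma}$ and write

$$\lfloor n/n_0\rfloor=\sum_{i=0}^{t}c_i2^i\qquad\text{with all }c_i\in\{1,2\}.$$

Every positive integer has such a representation. We cut the sorted fingerprints into $c_i$ parts of size $2^in_0$ for each $i$, in nondecreasing order of size. There are $O(\log n)$ parts, and each is at most twice as large as its predecessor. We cut each part into buckets of $k_0$ consecutive fingerprints.

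Fewer than $n_0$ keys are left over. A trie holds these keys and the first key of every bucket. It maps a key of $S$ to its part and bucket or, for a leftover key, to its final position.

**Hosts.** The host of a part is the concatenation of the pair strings of the previous part. The first part uses $n_0$ zeros, and the pair strings of the last part are stored verbatim. A part with $n'$ keys thus has at least $n'/4$ host bits, which we divide evenly among its upper and lower levels. By Theorem 8, each level needs only $2mB\log n=O(n'/\log n)$ of them. Reading a host word touches only bits that are stored verbatim, so there is no recursion across parts.

**Hash functions.** We use the following special case of a result of Christiani, Pagh and Thorup [5, Corollary 1]. Let the domain and range have size $n^{\Theta(1)}$, and let $\kappa\le n$. One can select a family that is $\kappa$-wise independent with probability $1-n^{-\Omega(1)}$, and draw a function from it, in time $O(\kappa n^\gamma)$. The function takes $O(\kappa n^\gamma\log n)$ bits and is evaluated in constant time.

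We draw one such function independently for each level of each part. Tags in the argument distinguish the different kinds of hash values. We choose $\kappa=n^{1/2+O(\gamma)}$ larger than $k_0$ and larger than the running time of one row sampler.

**Theorem 10.** *For every constant $\delta>0$ and every set of $n$ keys from a universe of size $u$, an MPHF with*

$$n\log e+O(n^{1/2+\delta}+\log u)$$

*bits and worst-case constant query time can be constructed in expected time $O(n^{1+\delta})$. The space includes all hash functions and tables.*

*Proof.* For bounded $n$, a table of fingerprints suffices. Otherwise we build the parts in order, and the levels of each part from top to bottom. With probability $1-o(1)$, the fingerprints are distinct and all selected families are $\kappa$-wise independent. Assume that this holds.

*Failures.* When a level begins, its nodes and its host are independent of its hash function. An algorithm that reads at most $\kappa$ values of a $\kappa$-wise independent function, even adaptively, sees independent uniform values. So Theorem 8 holds for each row sampler run on its own, and Lemma 9 holds for each bucket.

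For a fixed hash function, whether a sampler fails is determined by its row. By Theorem 4(a), each row that we actually produce therefore fails with probability at most $2n^{-3}$. There are $O(n)$ rows and buckets, so with probability $1-o(1)$ nothing fails. This argument needs no independence between rows.

*Space.* The right side of (7) is at most $Kg\lambda+1\le n^\gamma$. For failing rows we use $\log(2^BP(X))\le B$. Averaging over the hash function gives $\mathbb E[I]\le m(n^\gamma+1)$. By Theorem 4(b) and Jensen's inequality, every level has $\mathbb E[\Gamma]\le n^{1/2+O(\gamma)}$. All parts together have $O(\log n)$ levels. By Markov's inequality, the sum of all $\Gamma$ is at most $n^{1/2+O(\gamma)}$ with probability at least $3/4$.

By (7), the rows and heads of a level take at most the prices of its nodes plus $\Gamma+1$ bits, beyond the host. A pair string takes the prices of its pairs plus $w$ bits. It is counted once, either as a host or verbatim. By (1), all prices sum to at most $n\log e$. The extra $w$ bits per bucket, the first host, the trie, the tables and the hash functions of the levels take $n^{1/2+O(\gamma)}$ bits. The fingerprint function takes $O(\log u)$ bits.

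*Time.* By Theorems 4 and 8 and Lemma 9, an attempt takes time $n^{1+O(\gamma)}$. We start again if anything fails or if the space bound is exceeded. The expected number of attempts is constant.

A query makes one trie search and computes a constant number of digits, each in constant time. All nodes are balanced, so the bucket number and the digits determine a distinct position in $[n]$ for every key. Finally, we choose $\gamma$ so small that all exponents $O(\gamma)$ are at most $\delta$. ∎

If a larger overhead is acceptable, we can partition once more.

**Corollary 11.** *For every constant $\delta>0$ and every $\varepsilon\in[n^{-1/2+\delta},1]$, an MPHF with $n\log e+O(\varepsilon n+\log u)$ bits and constant query time can be constructed in expected time $O(n/\varepsilon^\delta)$.*

*Proof.* If $\varepsilon\le n^{-1/4}$, apply Theorem 10 with $\delta/4$.

Otherwise, hash the fingerprints pairwise independently into $t\approx\varepsilon^3n$ sets of sizes $n_i$. Repeat this until $\sum_in_i^2=O(n^2/t)$. Apply Theorem 10 to each set with $\delta'=\min(\delta/3,1/6)$. By concavity, the total overhead is $\sum_iO(1+n_i^{2/3})=O(\varepsilon n)$. The total time is of order

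$$t+\sum_in_i^{1+\delta'}\le t+n\Big(\sum_in_i^2/n\Big)^{\delta'}=O(n/\varepsilon^\delta).$$

The sets do not store fingerprint functions of their own. They share a list of $O(\log n)$ pairwise independent functions. Each set stores the index of the first function that is injective on it after truncation to $\lceil3\log n_i\rceil$ bits. These indices take $O(t)$ bits in expectation, and we repeat until they do.

The prefix sums of the set sizes and of the bit lengths are stored in Elias–Fano form with constant-time access [6, 8]. This takes $O(t\log(2+n/t)+\sqrt n)=O(\varepsilon n)$ bits. ∎

## 6 Conclusion and Future Work

Down to an overhead of $n^{1/2+\delta}$ bits, an MPHF can have constant query time and almost linear construction time together. The storage scheme of Theorem 4 applies to arbitrary distributions and may be useful for other data structures.

Several questions remain open. Our construction time is not linear. We do not claim that the exponent $1/2$ is optimal. It comes from the random fluctuation in Lemma 1(b). Our chains also rely on all nodes of a level having the same price, which is not the case for non-minimal perfect hashing. Finally, it would be interesting to see whether biased offsets help at practical parameters.

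## A Negative Result for Black-Box Seed Search

The seed search and encoding problem of [21] models the trials of seeds as independent coin flips. We show that in this model, a bound on the trials per seed must grow at least as $\varepsilon^{-1/2}$.

Consider $n$ independent sequences of fair coins. An algorithm inspects at most $T$ coins of each sequence and outputs a bit string. It *succeeds* if the string has at most $(1+\varepsilon)n$ bits and a fixed decoder, which sees only the string, names in every sequence an inspected coin that shows heads.

**Proposition 12.** *If the algorithm succeeds with probability at least $\frac12$, then $\varepsilon\ge\Omega(T^{-2})-O(1/n)$.*

*Proof.* Let $\eta^2=1/(32T^2)$. In a second experiment, the coins of sequence $i$ show heads with probability $(1+s_i\eta)/2$, where the $s_i$ are independent uniform signs. For fixed signs, a union bound over the strings bounds the success probability by $2^{\varepsilon n+1}\prod_i(1+s_i\eta)$. A probability is at most its square root. Averaging over the signs, the success probability $p'$ in the second experiment satisfies

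$$p'\le2^{(\varepsilon n+1)/2}(1-\eta^2/8)^n.$$

A run is determined by the algorithm's own randomness and by $T$ outcomes $o_j\in\{\pm1\}$ per sequence, listed in the order of inspection. For one sequence, the likelihood ratio of the second experiment to the first is

$$L=\tfrac12\prod_j(1+\eta o_j)+\tfrac12\prod_j(1-\eta o_j)\ge\tfrac12.$$

Under fair coins, $L$ has mean $1$ and variance $\sum_{j\ge1}\binom T{2j}\eta^{4j}\le T^2\eta^4$. Hence

$$\mathbb E[1/L]=1+\mathbb E[(L-1)^2/L]\le1+2T^2\eta^4=1+\eta^2/16.$$

The Cauchy–Schwarz inequality now gives

$$\tfrac14\le p'\cdot\mathbb E[1/L]^n\le2^{(\varepsilon n+1)/2}\,e^{-\eta^2n/16}.$$

Taking logarithms proves the claim. ∎
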